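\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\li}{\operatorname{li}}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}

\title{Number of consecutive integers with equally many divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\tau(n)$ be the number of divisors of $n$, and let $\Omega(n)$ and $\omega(n)$ count its prime factors with and without multiplicity. Let $f$ be any of these three functions. We prove that for every large $x$,
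\[
\#\{n\leq x\ :\ f(n)=f(n+1)\}\asymp\frac{x}{\sqrt{\ln\ln x}}\, .
\]
Erd\H{o}s, Pomerance and S\'ark\"ozy proved the upper bound in 1987 and conjectured that it gives the true order of magnitude. Our lower bound holds for the number of $n$ such that $n$ and $n+h$ have the same multiset of exponents in their factorizations. Up to a power of $\varphi(h)/h$, it is uniform over all shifts $h\leq x/2$ coprime to $30$.
\end{abstract}

\textsc{MSC2020 subject classification: 11N37, 11N36, 11N25}

\tableofcontents

\section{Introduction}

\subsection{Setting and main results}

The subject of this paper is the \textbf{Erd\H{o}s--Mirsky equation} $\tau(n)=\tau(n+1)$, together with its analogues for $\Omega$ and $\omega$. Whether it has infinitely many solutions was asked in~\cite{em}. After Spiro~\cite{spiro} had treated the shift $5040$ in place of $1$, Heath-Brown~\cite{hb} found $\gg x(\ln x)^{-7}$ solutions up to $x$, and Hildebrand~\cite{hil} raised this to $x(\ln\ln x)^{-3}$. In~\cite{eps2,eps3}, Erd\H{o}s, Pomerance and S\'ark\"ozy proved that for $f\in\{\tau,\Omega,\omega\}$,
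\begin{equation}\label{e.eps}
\#\{n\leq x\ :\ f(n)=f(n+1)\}\ll\frac{x}{\sqrt{\ln\ln x}}\, ,
\end{equation}
and conjectured that this is the right order. They obtained a matching lower bound for the inequality $|\omega(n)-\omega(n+1)|\leq 3$. Later, Schlage-Puchta~\cite{sp} showed that $\omega(n)=\omega(n+1)$ infinitely often, and Goldston, Graham, Pintz and Y\i ld\i r\i m~\cite{ggpy2} solved the three equations simultaneously, using their sieve for products of two primes~\cite{ggpy1}. Recently, Tao and Ter\"av\"ainen~\cite{tt} found asymptotic formulas for the three counts when $x$ avoids an exceptional set of logarithmic density zero. Such a set may contain very long intervals, and Hildebrand's bound is the best one we know of that is valid for all large $x$. Here we prove the conjectured lower bound for all large $x$.

\begin{theorem}\label{t.main}
There exist constants $0<c_1<c_2<+\infty$ such that for $f\in\{\tau,\Omega,\omega\}$ and all large $x$,
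\[
c_1\frac{x}{\sqrt{\ln\ln x}}\leq\#\{n\leq x\ :\ f(n)=f(n+1)\}\leq c_2\frac{x}{\sqrt{\ln\ln x}}\, .
\]
\end{theorem}

The \textbf{exponent pattern} of $p_1^{k_1}\cdots p_r^{k_r}$, where the $p_i$ are distinct primes and $k_i\geq1$, is the multiset $\{k_1,\dots,k_r\}$. It determines $\tau$, $\Omega$ and $\omega$. The lower bound above is the case $h=1$ of the following result.

\begin{theorem}\label{t.pattern}
There exist absolute constants $c>0$ and $x_0$ such that the following holds. For each $x\geq x_0$ and each positive integer $h\leq x/2$ coprime to $30$, the number of $n\leq x$ such that $n$ and $n+h$ have the same exponent pattern is at least
\[
c\left(\frac{\varphi(h)}{h}\right)^6\frac{x}{\sqrt{\ln\ln x}}\, .
\]
\end{theorem}

\begin{remark}
The shift may be of the same size as the integers being counted. For instance, there are $\gg x/\sqrt{\ln\ln x}$ solutions of $\tau(n)=\tau(n+h)$ up to $x$, uniformly over all primes $7\leq h\leq x/2$.
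\end{remark}

\begin{remark}
Theorem~\ref{t.main} settles the order of magnitude. We do not prove that the asymptotic formulas of~\cite{tt} hold for all $x$. Our method is independent of theirs and uses no estimate for correlations of multiplicative functions.
\end{remark}

The plan of the proof has an analogue in Rivera's work~\cite{riv} on nodal components of log-correlated Gaussian fields. Lower bounds for such counts usually come from a `barrier', that is, a local configuration which forces a component and has probability bounded from below. No such barrier exists when the variance of the field diverges. Rivera's remedy is to pin the field near zero at one point. This costs the inverse of a standard deviation, and a barrier then holds with conditional probability bounded from below.

The difference $\Omega(n+h)-\Omega(n)$ behaves like the value of such a field. Each scale of primes contributes equally to its variance, which is about $2\ln\ln x$. We pin the contribution of the primes below $x^\eps$ at zero and build the barrier from the remaining primes. The sieve of~\cite{ggpy1} takes over the role that the FKG inequality plays in~\cite{riv}.

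\subsection{Proof strategy}\label{ss.strategy}

Suppose that $u_3=u_1+u_2$, $n_3=n_1+n_2$ and $u_1n_2-u_2n_1=h$. Then
\begin{equation}\label{e.sides}
u_in_j=u_jn_i+h\qquad\text{for }(i,j)\in\{(1,2),(1,3),(3,2)\}\, .
\end{equation}
We call these three pairs $(i,j)$ the \textbf{sides}. The barrier says that two of the three $n_i$ often have exactly two large prime factors, but it does not say which two. This use of several linked equations comes from~\cite{hb,ggpy2}. It forces us to pin all three sides. That amounts to two conditions, and costs $1/\ln\ln x$ where we can afford only $1/\sqrt{\ln\ln x}$.

We recover the cost of the second condition by letting $(u_1,u_2)$ vary, so that a typical pinned pair $(n,n+h)$ is a side of many configurations. The weights must be chosen so that all three sides look typical. That there is room for this comes down to the inequality $3\ln2>2$.

\medskip

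We now fix notation. The letter $p$ denotes a prime, and $[a,b]$ is a least common multiple. The absolute constants $C$, $K\geq10C$ (both large) and $\eps<1/200$ are chosen in Lemmas~\ref{l.regular}, \ref{l.bases} and~\ref{l.barrier} respectively. Implied constants are absolute unless stated otherwise, $x$ is large, and $h$ is as in Theorem~\ref{t.pattern}. Set
\[
\lambda=\ln\ln x,\quad L=\lambda^{100},\quad y_0=(\ln x)^2,\quad y=e^L,\quad z=x^\eps,\quad \Lambda=\ln\frac{L}{\ln y_0}=\ln\frac{\lambda^{99}}2\, ,
\]
\[
\cP=\{p\ :\ y_0<p\leq y,\ p\nmid h\},\qquad \cQ=\{p\leq z\ :\ p\nmid 30h\}\setminus\cP\, .
\]
We write $\omega_\cP(n)$ for the number of primes of $\cP$ dividing $n$. For any integer $1\leq M\leq x^3$,
\begin{equation}\label{e.few}
\sum_{p\mid M,\ p>y_0}\frac1p\ll\frac1{\ln x},\qquad \sum_{p\mid M}\frac1p\leq\ln\lambda+O(1)\, .
\end{equation}
Hence, by Mertens' theorem,
\begin{equation}\label{e.mertens}
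\sum_{p\in\cP,\ \ln p>Le^{-r}}\frac1p=r+O(1)\qquad(0\leq r\leq\Lambda)\, .
\end{equation}

\begin{definition}
A squarefree integer $a$ with all its prime factors in $\cP$ is \textbf{regular} if $a\leq y^C$, $\omega(a)\leq C\Lambda$, and for each integer $0\leq r\leq\Lambda$ it has at least $0.49r-C$ prime factors $p$ with $\ln p>Le^{-r}$.

A \textbf{base} is a triple $u=(u_1,u_2,u_3)=(a_1t_1,\,a_2t_2,\,6a_3t_3)$ such that
\begin{itemize}
\item $u_3=u_1+u_2$, $u_2<u_1\leq2u_2$, and $u_1u_2u_3$ is squarefree and coprime to $h$;
\item the $a_i$ are regular, $t_1$ and $t_2$ are primes, $y^K<t_2\leq y^{2K}$, and $t_3$ has no prime factor $p\leq y$.
\end{itemize}

A \textbf{frame} is a base together with a triple $(\sigma_1,\sigma_2,\sigma_3)=(2b_1s_1,\,3b_2s_2,\,25b_3s_3)$ such that
\begin{itemize}
\item the $b_i$ are regular, and the $s_i$ are at most $z$ and have all their prime factors in $\cQ$;
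\item $b_1b_2b_3s_1s_2s_3$ is squarefree and coprime to $u_1u_2u_3$.
\end{itemize}
Its \textbf{weight} is $w=2^{-\omega(a_1a_2a_3b_1b_2b_3)}$. It is \textbf{pinned} if $\Omega(\sigma_i)-\Omega(u_i)$ does not depend on $i$.
\end{definition}

In a base we have $t_1>y^{K-C}$ and $u_i\leq y^{3K}$. The numbers $a_i,t_i,b_i,s_i$ are determined by $u_i$ and $\sigma_i$.

\begin{definition}
A \textbf{triangle} $T$ is a frame together with positive integers $n_i=\sigma_i\ell_i$, for $i=1,2,3$, such that
\begin{equation}\label{e.triangle}
n_3=n_1+n_2,\qquad u_1n_2-u_2n_1=h,\qquad x/8<u_2n_1\leq x/4\, ,
\end{equation}
where the $\ell_i$ are integers with no prime factor $p\leq z$. It has the weight $w(T)$ of its frame, and it is pinned if its frame is. It is \textbf{good} if at least two of the $\ell_i$ are products of two distinct primes. For each side we set $N_{ij}(T)=u_jn_i$.
\end{definition}

Since $u_2<u_1\leq2u_2$ and $h\leq x/2$, we have $N_{ij}(T)\leq x$ on each side. A triangle is determined by $N_{ij}(T)$, $u_i$ and $u_j$.

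In Section~\ref{s.upper} we prove that pinned triangles do not overlap too much.

\begin{theorem}\label{t.upper}
For each side $(i,j)$, the sum of $w(T)w(T')$ over pairs of distinct pinned triangles with $N_{ij}(T)=N_{ij}(T')$ is $O\left(x\lambda^{-3/2}L^{-4}\right)$.
\end{theorem}

In Section~\ref{s.lower} we combine pinning with the barrier to prove that many of them are good.

\begin{theorem}\label{t.lower}
The total weight of the good pinned triangles is $\gg(\varphi(h)/h)^3\,x\lambda^{-1}L^{-2}$.
\end{theorem}

\section{Proof of the main results}

Here we assume Theorems~\ref{t.upper} and~\ref{t.lower} and deduce the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{t.pattern}]
We first check that good pinned triangles produce solutions.

\begin{claim}\label{cl.pattern}
Let $T$ be a pinned triangle, and let $(i,j)$ be a side such that $\ell_i$ and $\ell_j$ are both products of two distinct primes. Then $N_{ij}(T)$ and $N_{ij}(T)+h$ have the same exponent pattern.
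\end{claim}
\begin{proof}
By~\eqref{e.sides} these numbers are $u_j\sigma_i\cdot\ell_i$ and $u_i\sigma_j\cdot\ell_j$. The prime factors of $u_j\sigma_i$ and $u_i\sigma_j$ are at most $z$, so it is enough to compare the patterns of these two integers. Up to squarefree factors coprime to $30$, they equal $2$ and $3$ on the side $(1,2)$, $12$ and $25$ on the side $(1,3)$, and $25$ and $18$ on the side $(3,2)$. In each case, all exponents are $1$ or $2$, and the exponent $2$ occurs equally often in both. Since $T$ is pinned, $\Omega(u_j\sigma_i)=\Omega(u_i\sigma_j)$. So the exponent $1$ also occurs equally often.
\end{proof}

By Theorem~\ref{t.lower}, there is a side $(i,j)$ for which the triangles of Claim~\ref{cl.pattern} have total weight
\[
M\gg(\varphi(h)/h)^3\,x\lambda^{-1}L^{-2}\, .
\]
Let $M(n)$ be the total weight of those with $N_{ij}(T)=n$. A regular number has at least $0.49\Lambda-O(1)$ prime factors, and $6\cdot0.49\cdot99\ln2>201$. So every triangle satisfies
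\[
w(T)\ll\lambda^{-201}\leq\lambda^{-1/2}L^{-2}\, .
\]
We use this for pairs of equal triangles, and Theorem~\ref{t.upper} for the other pairs. This gives
\[
\sum_nM(n)^2\ll M\lambda^{-1/2}L^{-2}+x\lambda^{-3/2}L^{-4}\, .
\]
By the Cauchy--Schwarz inequality,
\[
\#\{n\ :\ M(n)>0\}\geq\frac{M^2}{\sum_nM(n)^2}\gg\min\left(M\lambda^{1/2}L^2,\ \frac{M^2\lambda^{3/2}L^4}{x}\right)\gg\left(\frac{\varphi(h)}h\right)^6\frac{x}{\sqrt\lambda}\, .
\]
Each of these $n$ is at most $x$, and is a solution by Claim~\ref{cl.pattern}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
The upper bound is~\eqref{e.eps}. The lower bound follows from Theorem~\ref{t.pattern} with $h=1$.
\end{proof}

\section{Sieve estimates for linear forms}

This section gathers the tools from sieve theory that are used in Sections~\ref{s.upper} and~\ref{s.lower}.

\subsection{Three classical lemmas}

\begin{lemma}\label{l.brun}
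Let $k\leq4$ and let $F_1,\dots,F_k$ be linear polynomials with integer coefficients. Let $\cR$ be a set of primes in $(5,Z]$ such that, modulo each $p\in\cR$, each $F_l$ has exactly one root and these $k$ roots are distinct. Let $d_1,\dots,d_k$ be squarefree with all their prime factors in $\cR$. Consider the integers $m$, in an interval of length $X\geq Zd_1\cdots d_k$, such that for each $l$ the primes of $\cR$ dividing $F_l(m)$ are exactly those dividing $d_l$. There are none unless the $d_l$ are pairwise coprime, and in that case their number is
\[
\ll X\prod_{p\in\cR}\left(1-\frac kp\right)\prod_{p\mid d_1\cdots d_k}\frac1{p-k}\, .
\]
\end{lemma}
\begin{proof}
These $m$ lie in one class modulo $d_1\cdots d_k$ and avoid $k$ classes modulo each other prime of $\cR$. Apply Brun's upper bound sieve (Theorem 2.2 of~\cite{hr}).
\end{proof}

Next comes a case of the fundamental lemma (Lemma 6.3 of~\cite{ik}).

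\begin{lemma}\label{l.fundamental}
There is an absolute constant $C_1$ with the following property. Let $\cR$ be a set of primes in $[5,y]$ and let $X>0$. Suppose that a finite set of integers contains $X/\varphi(d)+r_d$ multiples of $d$, for each $d$ dividing $\prod_{p\in\cR}p$. Then the number of its elements with no prime factor in $\cR$ is at least
\[
\frac X2\prod_{p\in\cR}\left(1-\frac1{p-1}\right)-\sum_{d\leq y^{C_1}}|r_d|\, .
\]
\end{lemma}

Finally we need the Bombieri--Vinogradov theorem in the form given by Pan and Ding~\cite{pd}. Set $\li(t)=\int_2^{\max(t,2)}ds/\ln s$. For complex numbers $|c_a|\leq1$ supported on $a\leq Y^{2/3}$, let
\[
E_c(Y,q)=\max_{Y'\leq Y}\ \max_{(b,q)=1}\Bigg|\sum_{(a,q)=1}c_a\left(\#\{p\leq Y'/a\ :\ ap\equiv b \bmod q\}-\frac{\li(Y'/a)}{\varphi(q)}\right)\Bigg|\, .
\]

\begin{lemma}[\cite{pd}]\label{l.bv}
For all $A,\delta>0$, uniformly in $(c_a)$,
\[
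\sum_{q\leq Y^{1/2-\delta}}\tau(q)^AE_c(Y,q)\ll_{A,\delta}Y(\ln Y)^{-A}\, .
\]
\end{lemma}

The factor $\tau(q)^A$ is inserted as usual, by the Cauchy--Schwarz inequality and the trivial bound $E_c(Y,q)\ll Y(\ln Y)^2/q$. When $(c_a)$ is supported at $a=1$, this is the Bombieri--Vinogradov theorem itself.

\subsection{A uniform evaluation of smooth sieve sums}

Our linear forms have coefficients as large as a power of $x$. So we check that the Fourier-analytic evaluation of sieve sums, as in~\cite{polymath}, has the uniformity we need. Let $x^{1/5}\leq R\leq x$ and $\kappa\in\{2,3\}$. Let $g$ be multiplicative on squarefree integers, with
\begin{equation}\label{e.density}
0\leq g(p)\leq\min(1/2,3/p)\ \text{ for all }p,\qquad g(p)=\kappa/p+O(p^{-2})\ \text{ for all but }O(\ln x)\text{ primes}.
\end{equation}
For a smooth function $F:\R\to\R$ supported in $[-4,1]$, set
\[
Q_g(F)=\sum_{d,e}\mu(d)\mu(e)g([d,e])F\left(\frac{\ln d}{\ln R}\right)F\left(\frac{\ln e}{\ln R}\right),\qquad \fS(g)=\prod_p\frac{1-g(p)}{(1-1/p)^{\kappa}}\, .
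\]

\begin{lemma}\label{l.smooth}
As $x\to+\infty$, uniformly in $g$ and for $F$ in any family bounded in each $C^k$ norm,
\[
Q_g(F)=\frac{\fS(g)}{(\ln R)^\kappa}\left(\int_0^\infty F^{(\kappa)}(t)^2\frac{t^{\kappa-1}}{(\kappa-1)!}\,dt+o(1)\right).
\]
\end{lemma}
\begin{proof}
Write $F(t)=\int f(\xi)e^{-(1+i\xi)t}d\xi$, where $f$ is rapidly decreasing. With $s=(1+i\xi)/\ln R$ and $s'=(1+i\xi')/\ln R$,
\[
Q_g(F)=\iint f(\xi)f(\xi')\prod_p\left(1-g(p)\left(p^{-s}+p^{-s'}-p^{-s-s'}\right)\right)d\xi\,d\xi'\, .
\]
The product is $O((\ln R)^9)$ and $\fS(g)\geq\lambda^{-O(1)}$, so we may restrict to $|\xi|,|\xi'|\leq\sqrt{\ln R}$. Write the product as
\[
\left(\frac{\zeta(1+s+s')}{\zeta(1+s)\zeta(1+s')}\right)^\kappa\prod_pH_p(s,s')
\]
by factoring out the Euler factors of $\zeta$. Then $\prod_pH_p(0,0)=\fS(g)$. The ratio $H_p(s,s')/H_p(0,0)$ is $1+O((|s|+|s'|)p^{-1}\ln p)$ at the exceptional primes of~\eqref{e.density}, and $1+O((|s|+|s'|)p^{-2}\ln p)$ at the others. The sum of $p^{-1}\ln p$ over the exceptional primes is $O(\lambda)$. So in our range the product equals
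\[
(1+o(1))\frac{\fS(g)}{(\ln R)^\kappa}\left(\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\right)^\kappa .
\]
To conclude, extend the integral to $\R^2$ again, insert
\[
(2+i\xi+i\xi')^{-\kappa}=\int_0^\infty e^{-(2+i\xi+i\xi')t}\frac{t^{\kappa-1}}{(\kappa-1)!}\,dt\, ,
\]
and integrate in $\xi$ and $\xi'$ first.
\end{proof}

\section{The upper bound for overlapping triangles}\label{s.upper}

This section is devoted to Theorem~\ref{t.upper}. In Subsection~\ref{ss.divisors} we bound a sum over pairs of bases. In Subsection~\ref{ss.upper} we reduce the theorem to that sum. For nonzero integers $n$ we set
\[
\rho(n)=\frac{4^{-\omega_\cP(n)}}{|n|},\qquad\psi(n)=\prod_{p\mid n}\left(1+\frac3p\right).
\]
Let $\cV$ be the set of squarefree $v\leq y^{3K}$ each of whose prime factors lies in $\cP$ or exceeds $y$. Note that $\sum_{y<p\leq y^{3K}}1/p\ll1$.

\subsection{Divisor computations}\label{ss.divisors}

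\begin{lemma}\label{l.psi}
Let $\alpha,\beta\leq y^{6K}$ be positive integers with no prime factor $p\leq y_0$, and let $y_0\leq Y\leq y^{3K}$. Then
\[
\sum_{Y\leq p\leq36Y,\ \alpha p\neq\beta}\frac{\psi(\alpha p-\beta)}p\ll\frac1{\ln Y}\, .
\]
\end{lemma}
\begin{proof}
The integer $D=\alpha p-\beta$ has $O(L)$ prime factors, so those exceeding $L$ contribute a bounded factor to $\psi(D)$. Hence $\psi(D)\ll\sum_q3^{\omega(q)}/q$, where $q$ runs over the squarefree divisors of $D$ with no prime factor above $L$. By Rankin's trick with exponent $1/\ln L$, the terms with $q>\sqrt{y_0}=e^\lambda$ contribute at most $e^{-\lambda/\ln L}(\ln L)^{O(1)}\ll1$.

For $q\leq\sqrt{y_0}$, the condition $q\mid D$ puts $p$ in one reduced class modulo $q$. By the Brun--Titchmarsh inequality, the sum of $1/p$ over that class is $O(1/(\varphi(q)\ln Y))$. The lemma follows because $\sum_q3^{\omega(q)}/(q\varphi(q))$ converges.
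\end{proof}

The next lemma is the reason for requiring regularity at every scale. Restrictions of this kind go back to the work of Maier and Tenenbaum~\cite{mt} on close divisors.

\begin{lemma}\label{l.close}
We have
\[
\sum\rho([a,a'])\rho([v,v'])\psi(av'-a'v)\ll e^{3\Lambda/2}L^{-1}\, ,
\]
where the sum is over regular $a,a'$ and $v,v'\in\cV$ such that $(aa',vv')=1$, $av'\neq a'v$ and $1/6\leq av'/(a'v)\leq6$.
\end{lemma}
\begin{proof}
Let $d=(a,a')$ and $f=(v,v')$, and write $a=de_1$, $a'=de_2$, $v=fe_3$, $v'=fe_4$. The six factors are pairwise coprime. By~\eqref{e.few}, the summand is
\[
\ll\rho(d)\rho(f)\rho(e_1)\rho(e_2)\rho(e_3)\rho(e_4)\,\psi(e_1e_4-e_2e_3)\, .
\]
Since $av'\neq a'v$, the product $e_1e_2e_3e_4$ has a largest prime factor $P>y_0$. We group the terms according to the integer
\[
r=\max\left(0,\lfloor\ln(L/\ln P)\rfloor\right)\leq\Lambda
\]
and to the index $l$ for which $P\mid e_l$. Within a group we sum in four steps.

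First fix $e_l/P$ and the other three $e$'s. The condition $1/6\leq e_1e_4/(e_2e_3)\leq6$ confines $P$ to an interval $[Y,36Y]$, where $Y$ is its least admissible value. We have $\ln Y>Le^{-r-1}$. By Lemma~\ref{l.psi}, the sum over $P$, including the factor $\psi$, is $O(e^r/L)$.

Second, if $r\geq1$, the remaining prime factors of the $e$'s satisfy $\ln p\leq Le^{-r}$. By~\eqref{e.mertens}, each of the four sums over the $e$'s is $O(e^{(\Lambda-r)/4})$. This bound also holds for $r=0$.

Third, the sum over $f$ is $O(e^{\Lambda/4})$.

Finally, each prime factor of $a$ with $\ln p>Le^{-r}$ divides $d$. Since $a$ is regular, the number $k(d)$ of such prime factors of $d$ is at least $0.49r-C$. So the sum over $d$ is
\[
\ll2^{-0.49r}\sum_d2^{k(d)}\rho(d)\ll2^{-0.49r}e^{(\Lambda+r)/4}\leq e^{\Lambda/4-0.08r}\, .
\]

The product of these bounds is $O(e^{3\Lambda/2}L^{-1}e^{-0.08r})$, which we sum over $r$ and $l$.
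\end{proof}

\begin{lemma}\label{l.pairs}
Let $\{i,j,k\}=\{1,2,3\}$. Summing over pairs of distinct bases $u,u'$ with $(u_iu_i',u_ju_j')=1$, we have
\[
\sum2^{-\omega(a_k)-\omega(a_k')}\rho([u_i,u_i'])\rho([u_j,u_j'])\ll e^{5\Lambda/2}L^{-4}\, .
\]
\end{lemma}
\begin{proof}
The sum is symmetric in $i$ and $j$, so we may assume that $i\neq3$. Write
\[
u_i=at,\qquad u_j=\gamma v,\qquad u_k=|at\pm\gamma v|\, .
\]
Here $a$ is regular, $t>y^{K-C}$ is prime and $v\in\cV$. The number $\gamma\in\{1,6\}$ and the sign depend only on $j$. We use the same notation for $u'$. In any base $1/3\leq u_i/u_j\leq2$, so $t\in[U/3,2U]$, where $U=\gamma v/a\geq y^{K-C}/2$.

Fix $a$ and $v$. Apply Lemma~\ref{l.brun} to the polynomials $t$ and $at\pm\gamma v$, with $\cR$ the set of primes in $(5,y]$ not dividing $av$. We take $d_1=1$ and sum over $d_2=a_k\leq y^C$. By~\eqref{e.few} and~\eqref{e.mertens},
\begin{equation}\label{e.one}
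\sum_t\frac{2^{-\omega(a_k)}}t\ll L^{-2}\prod_{p\in\cP}\left(1+\frac1{2(p-2)}\right)\ll e^{\Lambda/2}L^{-2}\, .
\end{equation}
If $t\neq t'$ then $[u_i,u_i']=[a,a']tt'$. Using~\eqref{e.one} twice, such pairs contribute
\[
\ll e^\Lambda L^{-4}\sum_{a,a'}\rho([a,a'])\sum_{v,v'}\rho([v,v'])\ll e^\Lambda L^{-4}\cdot e^{3\Lambda/4}\cdot e^{3\Lambda/4}\, .
\]

Now suppose that $t=t'$. The fractions $u_i/u_j$ and $u_i'/u_j'$ are reduced and the bases are distinct, so $D=av'-a'v\neq0$. Also, $1/6\leq av'/(a'v)\leq6$. Fix $a,a',v,v'$ and apply Lemma~\ref{l.brun} to $t$, $at\pm\gamma v$ and $a't\pm\gamma v'$, with $\cR$ the set of primes in $(5,y]$ not dividing $aa'vv'D$. Here $d_1=1$, while $d_2$ and $d_3$ are the parts of $a_k$ and $a_k'$ made of primes of $\cR$. As above,
\[
\sum_t\frac{2^{-\omega(a_k)-\omega(a_k')}}t\ll e^\Lambda L^{-3}\psi(D)\, .
\]
By Lemma~\ref{l.close}, these pairs also contribute $O(e^{5\Lambda/2}L^{-4})$.
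\end{proof}

\subsection{Proof of Theorem~\ref{t.upper}}\label{ss.upper}

Two pinned triangles with a common side satisfy three pinning conditions between them. We show that each one costs a factor $\lambda^{-1/2}$.

\begin{proof}[Proof of Theorem~\ref{t.upper}]
Let $k$ be the third index. Let $T\neq T'$ be pinned triangles with $N_{ij}(T)=N_{ij}(T')=N$. Their bases $u,u'$ are distinct, and
\begin{equation}\label{e.class}
N\equiv0\bmod[u_j,u_j'],\qquad N\equiv-h\bmod[u_i,u_i']\, .
\end{equation}
Since bases are coprime to $h$, this forces $(u_iu_i',u_ju_j')=1$. By Lemma~\ref{l.pairs}, it is enough to prove the following.

\begin{claim}
For fixed distinct bases $u,u'$ with $(u_iu_i',u_ju_j')=1$, the sum of $w(T)w(T')$ over such pairs is
\[
\ll x\lambda^{-3/2}e^{-5\Lambda/2}\,2^{-\omega(a_k)-\omega(a_k')}\rho([u_i,u_i'])\rho([u_j,u_j'])\, .
\]
\end{claim}

Set $M=[u_i,u_i'][u_j,u_j']$ and $\Delta=u_iu_j'-u_i'u_j\neq0$. Let $W$ be the product of the primes dividing $30\Delta\prod_lu_lu_l'$. Then $MW\leq y^{O(1)}<z$. The pair $(T,T')$ is determined by $N\leq x$, and by~\eqref{e.class} $N$ lies in one of $W$ classes modulo $MW$. We fix one class and write $N=N_0+MWm$.

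The numbers $n_i=N/u_j$, $n_j=(N+h)/u_i$ and $n_k$, and their analogues for $T'$, are linear polynomials in $m$ with integer coefficients. Their residues modulo $W$ do not depend on $m$. Up to sign, $u_iu_jn_k$ equals $u_iN\pm u_j(N+h)$, where $|u_i\pm u_j|=u_k$.

Let $\cR$ be the set of primes $p\leq z$ not dividing $Wh$. Modulo $p\in\cR$, the four polynomials $n_i,n_j,n_k,n_k'$ vanish exactly when $N$ is congruent to
\[
0,\qquad-h,\qquad\mp\frac{u_jh}{u_i\pm u_j},\qquad\mp\frac{u_j'h}{u_i'\pm u_j'}
\]
respectively. These four classes are distinct by the choice of $W$. Let $d_1,d_2,d_3,d_4$ be the parts of $n_i,n_j,n_k,n_k'$ made of primes of $\cR$. They are squarefree and at most $z^2$. The corresponding parts of $n_i'$ and $n_j'$ are again $d_1$ and $d_2$. By Lemma~\ref{l.brun}, the number of $m$ giving a prescribed $(d_1,\dots,d_4)$ is
\begin{equation}\label{e.four}
\ll\frac x{MW}\prod_{p\in\cR}\left(1-\frac4p\right)\prod_{p\mid d_1d_2d_3d_4}\frac1{p-4}\, .
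\end{equation}

The part of $N$ made of primes of $\cP$ is $a_jb_i=a_j'b_i'$. It has at least $\omega([a_j,a_j'])+\omega_\cP(d_1)$ prime factors. The same reasoning applies to $N+h$, and so
\begin{equation}\label{e.weights}
w(T)w(T')\leq2^{-\omega(a_k)-\omega(a_k')}\,4^{-\omega([a_i,a_i'])-\omega([a_j,a_j'])}\cdot4^{-\omega_\cP(d_1d_2)}\,2^{-\omega_\cP(d_3d_4)}\, .
\end{equation}
Moreover, the set of primes of $W$ dividing any given $n_l$ or $n_l'$ does not depend on $m$. Since $T$ and $T'$ are pinned, the three differences $\omega(d_l)-\omega(d_1)$, for $l=2,3,4$, therefore take values that depend only on $u$, $u'$ and $N_0$.

We multiply~\eqref{e.four} by~\eqref{e.weights} and sum over the $d_l$. First fix their prime factors in $\cP$ and sum over those in $\cQ$. By~\eqref{e.few} and~\eqref{e.mertens},
\[
\eta:=\sum_{p\in\cR\cap\cQ}\frac1{p-4}=\lambda+O(\ln\lambda)\, .
\]
For some integers $e_1,\dots,e_4$, the primes of $\cQ$ contribute
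\[
\ll\sum_r\prod_{l=1}^4e^{-\eta}\frac{\eta^{r+e_l}}{(r+e_l)!}\leq\left(\max_re^{-\eta}\frac{\eta^r}{r!}\right)^3\ll\lambda^{-3/2}\, ,
\]
where the sum is over those $r$ for which all $r+e_l\geq0$. Next, by~\eqref{e.few} and~\eqref{e.mertens}, the primes of $\cP$ contribute
\[
\prod_{p\in\cR\cap\cP}\left(1-\frac4p\right)\left(1+\frac{\frac14+\frac14+\frac12+\frac12}{p-4}\right)\ll e^{-5\Lambda/2}\, .
\]
Adding up the $W$ classes proves the claim, and with it the theorem.
\end{proof}

\section{The lower bound for pinned triangles}\label{s.lower}

We turn to Theorem~\ref{t.lower}. Nothing from Section~\ref{s.upper} is needed. The argument has three steps.
\begin{itemize}
\item We show that there are many frames, and that pinning them costs a factor $1/\lambda$ (Subsection~\ref{ss.counting}).
\item We show that each frame carries good triangles in the expected order of magnitude, up to errors whose sum is negligible (Subsection~\ref{ss.barrier}). This is the barrier.
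\item We add up over the pinned frames (Subsection~\ref{ss.lower}).
\end{itemize}

\subsection{Three counting lemmas}\label{ss.counting}

\begin{lemma}\label{l.regular}
If $C$ is large enough, then for each positive integer $M\leq x$,
\[
\sum_{a\textup{ regular},\ (a,M)=1}\frac{2^{-\omega(a)}}a\gg e^{\Lambda/2}\, .
\]
\end{lemma}
\begin{proof}
Choose a divisor $a$ of $\prod_{p\in\cP}p$ with probability proportional to $2^{-\omega(a)}/a$. The normalizing constant is $\asymp e^{\Lambda/2}$. The primes $p\in\cP$ divide $a$ independently, with probabilities $1/(2p+1)$. By Markov's inequality, the events $a>y^C$ and $\omega(a)>C\Lambda$ have probability $O(1/C)$.

By~\eqref{e.mertens}, the number of $p\mid a$ with $\ln p>Le^{-r}$ has mean $r/2+O(1)$. By Chernoff's bound with parameter $1/100$, it is less than $0.49r-C$ with probability $O(e^{-C/100-r/20000})$. Summing over $r$, we see that for $C$ large, $a$ is regular with probability at least $1/2$. By~\eqref{e.few}, $(a,M)>1$ with probability $o(1)$.
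\end{proof}

\begin{lemma}\label{l.bases}
Take $K=10(C+C_1)$. Then
\[
\sum_{u\textup{ base}}\frac{2^{-\omega(a_1a_2a_3)}}{u_1u_2}\gg e^{3\Lambda/2}L^{-2}\, .
\]
\end{lemma}
\begin{proof}
Fix coprime regular $a_1,a_2$ and a prime $t_2\in(y^K,y^{2K}]$ not dividing $h$. Set $u_2=a_2t_2$ and $U=u_2/a_1\geq y^{K-C}$. For each regular $a_3$ coprime to $a_1a_2$, consider the numbers $u_3=a_1t+u_2$, with $t\in(U,2U]$ prime, such that $u_3\equiv6\bmod36$ and $a_3\mid u_3$. These conditions put $t$ in one reduced class modulo $36a_3$. No prime factor of $a_1a_2$ divides $u_3$.

We sift these numbers by the primes in $[5,y]$ not dividing $a_1a_2a_3$, using Lemma~\ref{l.fundamental}. The main term is $\gg U/(a_3L^2)$. The remainders involve moduli $36a_3d\leq U^{1/3}$, so by Lemma~\ref{l.bv} their sum over $a_3$ and $d$ is $O(UL^{-10})$. A surviving $t$ determines $a_3$. By Lemma~\ref{l.regular}, the sum of $2^{-\omega(a_3)}$ over the surviving $t$ is $\gg Ue^{\Lambda/2}L^{-2}$.

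Now discard $t$ if $t\mid ht_2$, or if $p^2\mid u_3$ for some $p>y_0$, or if $p\mid(u_3,h)$ for some $p>y$. Counting all integers $t\leq2U$, we discard at most
\[
O\left(\ln x+U/y_0+\sqrt{u_2}+(U/y)\ln x\right)=o(UL^{-2})
\]
values. Each remaining $t$ gives a base $(a_1t,u_2,u_3)$, with $u_1\leq2a_1U$. Finally we sum over $t_2$, using $\sum1/t_2\gg1$, and over $a_1$ and $a_2$, using Lemma~\ref{l.regular}.
\end{proof}

The last lemma gives the cost of pinning.

\begin{lemma}\label{l.pinning}
Fix a base $u$ and regular $b_1,b_2,b_3$ such that $b_1b_2b_3$ is squarefree and coprime to $u_1u_2u_3$. Summing over the $(s_1,s_2,s_3)$ that complete these to a pinned frame, we have
\[
\sum\frac1{s_1s_2s_3}\gg\frac1\lambda\left(\frac{\varphi(h)}h\,e^{-\Lambda}\ln x\right)^3 .
\]
\end{lemma}
\begin{proof}
We use only the primes $p\leq z^{1/30}$ of $\cQ$ that do not divide $u_1u_2u_3$. Let $\cQ'$ consist of those in $(y,z^{1/(10\lambda)}]$, and $\cQ''$ of the others. Let $\eta'$ and $\eta''$ be the corresponding sums of $1/p$. Then
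\[
\eta'=\lambda+O(\ln\lambda),\qquad\eta''\ll\ln\lambda,\qquad e^{\eta'+\eta''}\gg\frac{\varphi(h)}h\,e^{-\Lambda}\ln x\, .
\]
Write $s_i=s_i's_i''$ accordingly.

The triples $(s_i'')$ with squarefree product have total mass $\prod_{p\in\cQ''}(1+3/p)\asymp e^{3\eta''}$ for the weight $1/(s_1''s_2''s_3'')$. Under the normalized measure, $\ln(s_1''s_2''s_3'')$ has mean at most $(1/10+o(1))\ln z$, and $\omega(s_1''s_2''s_3'')$ has mean $O(\ln\lambda)$. By Markov's inequality, at least half of the mass is carried by triples whose product is at most $\sqrt z$ and has at most $\sqrt\lambda$ prime factors. Fix such a triple.

We have $\omega(u_i),\omega(b_i)\ll\ln\lambda$. So the pinning condition prescribes the differences between the numbers $r_i=\omega(s_i')$, and the prescribed values are $O(\sqrt\lambda)$. Take any $r_1$ with $|r_1-\eta'|\leq\sqrt\lambda$, which determines $r_2$ and $r_3$. Since $r_i\leq2\lambda$, we automatically have $s_i'\leq z^{1/5}$, so $s_i\leq z$.

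Let $r=r_1+r_2+r_3$. Choosing $r$ distinct primes of $\cQ'$ one after another, we get
\[
\sum\frac1{s_1's_2's_3'}\geq\frac{(\eta'-r/y)^r}{r_1!\,r_2!\,r_3!}\gg e^{3\eta'}\lambda^{-3/2}
\]
by Stirling's formula. There are $\gg\sqrt\lambda$ choices of $r_1$, and the lemma follows.
\end{proof}

\subsection{The barrier}\label{ss.barrier}

The following lemma is a counting version of the theorem of~\cite{ggpy1} on triples of linear forms, with coefficients that grow like a power of $x$. We use the sieve weight of~\cite{ggpy1}, and we remove small prime factors as Pintz does in~\cite{pintz}.

\begin{lemma}\label{l.barrier}
If $\eps$ is small enough, there is an absolute constant $c>0$ such that the number of good triangles with a given frame is at least
\[
\frac{c\,x}{u_1u_2\sigma_1\sigma_2\sigma_3(\ln x)^3}-E\, ,
\]
where $E\geq0$ depends on the frame, and the sum of $E$ over all frames is $O(x/\ln x)$.
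\end{lemma}

\begin{proof}
We begin with the choice of the weight. For a function $F$ and $r\geq0$, set $F_r(t)=F(t)-F(t+r)$ and
\[
I=\frac12\int_0^\infty F'''(t)^2\,t^2\,dt,\qquad J(r)=\int_0^\infty F_r''(t)^2\,t\,dt,\qquad J=\int_0^2\frac{J(r)}{r(4-r)}\,dr\, .
\]

\begin{claim}\label{cl.numerics}
There is a smooth $F$ supported in $[-1,1]$ such that $3J>I$.
\end{claim}
\begin{proof}
Only the values of $F''$ on $[0,+\infty)$ matter. First take $F''(t)=(1-t)+3(1-t)^2$ on $[0,1]$ and $F=0$ on $[1,+\infty)$. Then $I=\frac12\int_0^1(7-6t)^2t^2dt=19/15$. Direct integration gives $J(r)=41/60$ for $r\geq1$, and
\[
J(r)=\frac{11}2r^2-\frac{29}3r^3+\frac{25}4r^4-\frac75r^5\qquad(0\leq r\leq1)\, .
\]
For $k=0,1,2,3$, the integrals $\int_0^1J(r)r^{k-1}dr$ exceed $0.8102$, $0.4333$, $0.2833$ and $0.2067$ respectively. Expanding $1/(4-r)$ on $[0,1]$, we get
\[
J>\frac{0.8102}4+\frac{0.4333}{16}+\frac{0.2833}{64}+\frac{0.2067}{256}+\frac{41}{60}\cdot\frac{\ln3}4>0.4225>\frac{19}{45}=\frac I3\, .
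\]
Now approximate $F'''$ on $(0,1)$, boundedly and pointwise, by smooth functions with compact support in $(0,1)$. Integrate three times from $+\infty$ and cut off smoothly on $[-1,0]$. Along the approximation $J(r)\ll r^2$, so $I$ and $J$ converge by dominated convergence.
\end{proof}

We fix this $F$, which does not depend on $\eps$. Set $\theta=1/4-10\eps$, $R=x^\theta$ and $r_p=\ln p/\ln R$.

\medskip\noindent\emph{The linear forms.}
Fix a frame and let $\sigma=\sigma_1\sigma_2\sigma_3$. The integer solutions $(n_1,n_2,n_3)$ of the two equations in~\eqref{e.triangle} form a progression with difference $(u_1,u_2,u_3)$. The $\sigma_i$ are pairwise coprime and $(\sigma_i,u_i)=1$. So the solutions with $\sigma_i\mid n_i$ for each $i$ are given by
\[
n_i=\sigma_i\ell_i(m),\qquad\ell_i(m)=\alpha_im+\beta_i,\qquad\alpha_i=u_i\sigma/\sigma_i\leq z^4\, .
\]
The inequality in~\eqref{e.triangle} puts $m$ in an interval of length
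\[
X=\frac x{8u_1u_2\sigma}\geq x^{1-4\eps}\, ,
\]
on which $x^{1-2\eps}\leq\ell_i(m)\leq x$. All sums over $m$ below are over this interval.

By~\eqref{e.sides}, a prime that divides both $n_i$ and $u_i$, or both $n_i$ and $n_j$ with $j\neq i$, divides $h$. Since $(\alpha_i,h)=1$, it follows that $(\alpha_i,\beta_i)=1$. It also follows that two of the $\ell_i$ have no common root modulo a prime $p\nmid h$.

Let $\nu_p$ be the number of roots of $\ell_1\ell_2\ell_3$ modulo $p$. Then $\nu_p\leq3$, with equality unless $p\mid h\alpha_1\alpha_2\alpha_3$. Also $\nu_2=\nu_3=\nu_5=1$, because each of $2,3,5$ divides exactly two of the $\alpha_i$. Thus $g(p)=\nu_p/p$ satisfies~\eqref{e.density} with $\kappa=3$, and $\fS(g)\gg1$. Set
\[
\Theta(m)=\sum_{d\mid\ell_1\ell_2\ell_3(m)}\mu(d)F\left(\frac{\ln d}{\ln R}\right),\qquad V=\frac{X\,\fS(g)}{(\ln R)^3}\, .
\]
Expanding the square and applying Lemma~\ref{l.smooth},
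\begin{equation}\label{e.s0}
\sum_m\Theta(m)^2=XQ_g(F)+O(x^{1/2})=(I+o(1))V\, .
\end{equation}

\medskip\noindent\emph{Small prime factors.}
Suppose that $p\leq z$ divides $\ell_1\ell_2\ell_3(m)$. Then $\Theta(m)$ is unchanged if we restrict to $d$ coprime to $p$ and replace $F$ by $F_{r_p}$. Let $g_p$ be obtained from $g$ by setting its value at $p$ to zero. The functions $F_r/r$, for $0<r\leq1$, form a bounded family in each $C^k$. By Lemma~\ref{l.smooth}, $Q_{g_p}(F_{r_p})\ll r_p^2\,\fS(g)(\ln R)^{-3}$. Therefore
\begin{equation}\label{e.small}
\sum_{p\leq z}\ \sum_{m:\ p\mid\ell_1\ell_2\ell_3(m)}\Theta(m)^2=\sum_{p\leq z}\left(\frac{\nu_p}pXQ_{g_p}(F_{r_p})+O(x^{1/2})\right)\leq(C_2\eps^2+o(1))V\, ,
\end{equation}
where $C_2$ depends only on $F$.

\medskip\noindent\emph{Products of two primes.}
Let $\{i,j,k\}=\{1,2,3\}$. Let $S_i$ be the sum of $\Theta(m)^2$ over those $m$ for which $\ell_i(m)=pp'$, with $p,p'$ prime, $z<p\leq x^{1/2-2\eps}$ and $p\nmid h$. For such $m$ we have $p'\geq x^{1/2}$ and $p\nmid\ell_j\ell_k(m)$. So
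\[
\Theta(m)=\sum_{d\mid\ell_j\ell_k(m),\ d\leq R}\mu(d)F_{r_p}\left(\frac{\ln d}{\ln R}\right),
\]
and each $d$ here is coprime to $\ell_i(m)$.

Expand the square and put $D=[d,e]$. The conditions $D\mid\ell_j\ell_k(m)$ and $(D,\ell_i(m))=1$ place $\ell_i(m)$ in one of at most $3^{\omega(D)}$ reduced classes modulo $\alpha_iD$. The number of these classes, divided by $\varphi(\alpha_iD)$, equals $g^*(D)/\varphi(\alpha_i)$. Here $g^*$ is multiplicative, and on primes $q$,
\[
g^*(q)=\frac{\nu_q}q\quad\text{if }q\mid\alpha_i,\qquad g^*(q)=\frac{\nu_q-1}{q-1}\quad\text{if }q\nmid\alpha_i\, .
\]
Let $g_p^*$ be obtained from $g^*$ by setting its value at $p$ to zero. It satisfies~\eqref{e.density} with $\kappa=2$, and
\[
\fS(g_p^*)=(1+o(1))\frac{\varphi(\alpha_i)}{\alpha_i}\fS(g)\, .
\]
The polynomial $\ell_i$ maps our interval onto an interval $(Y_1,Y_2]$ of length $\alpha_iX$. Replacing the number of primes $p'$ in each class by its expected value, we write
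\[
S_i=\sum_p\frac{\li(Y_2/p)-\li(Y_1/p)}{\varphi(\alpha_i)}\,Q_{g_p^*}(F_{r_p})+E_i\, .
\]
The numerator is at least $\alpha_iX/(p\ln(x/p))$, and has this order of magnitude. By Lemma~\ref{l.smooth} and Mertens' theorem,
\begin{equation}\label{e.s1}
S_i\geq(J_\eps+o(1))V-|E_i|,\qquad J_\eps=\theta\int_{\eps/\theta}^{(1/2-2\eps)/\theta}\frac{J(r)}{r(1-\theta r)}\,dr\, .
\end{equation}
Note that $J_\eps\to J$ as $\eps\to0$.

\medskip\noindent\emph{The errors.}
With $f$ and $s$ as in the proof of Lemma~\ref{l.smooth},
\[
F_{r_p}\left(\frac{\ln d}{\ln R}\right)=\int f(\xi)\,d^{-s}(1-p^{-s})\,d\xi\, .
\]
This separates $p$ from $d$ and $e$. Let $c_p=(1-p^{-s})(1-p^{-s'})/4$ for the primes $p$ allowed in $S_i$, and let $c_a=0$ otherwise. This sequence does not depend on the frame. Since $u_jn_i\leq2x$, we have $Y_2\leq Y:=2x/(u_j\sigma_i)$, and
\[
|E_i|\ll\iint|f(\xi)f(\xi')|\sum_{d,e\leq R}3^{\omega([d,e])}E_c\left(Y,\alpha_i[d,e]\right)d\xi\,d\xi'\, .
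\]

Now sum over the frames with given $u_j$ and $\sigma_i$. Such a frame is determined by $(u_i,\sigma_j,\sigma_k)$, whose product is $\alpha_i$. So each modulus $q$ appears with total multiplicity at most $\tau(q)^{O(1)}$. Moreover $q\leq x^{1/2-16\eps}$, while $Y\geq x^{1-2\eps}$. By Lemma~\ref{l.bv}, the sum is $O(Y(\ln x)^{-3})$. Summing over $u_j$ and $\sigma_i$, we find that the sum of $|E_i|$ over all frames is $O(x/\ln x)$.

\medskip\noindent\emph{Conclusion.}
By Claim~\ref{cl.numerics}, we can fix $\eps$ so small that $\delta:=3J_\eps-I-2C_2\eps^2>0$. Let $B(m)$ be the number of $i$ such that $\ell_i(m)$ is a product of two distinct primes. Let $\sum^*$ denote summation over the $m$ such that $\ell_1\ell_2\ell_3(m)$ has no prime factor $p\leq z$. These $m$ correspond exactly to the triangles with our frame. Since $B(m)-1\leq2$, the estimates~\eqref{e.s0}, \eqref{e.small} and~\eqref{e.s1} give
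\[
{\sum_m}^*(B(m)-1)\Theta(m)^2\geq(\delta+o(1))V-|E_1|-|E_2|-|E_3|\, .
\]
Only good triangles give positive terms on the left. Each term is $O(1)$, because $\ell_1\ell_2\ell_3(m)$ has at most $3/\eps$ prime factors. Since $V\gg X(\ln x)^{-3}$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{t.lower}}\label{ss.lower}

\begin{proof}[Proof of Theorem~\ref{t.lower}]
We sum over the pinned frames, using Lemma~\ref{l.pinning} for the $s_i$, Lemma~\ref{l.regular} for each $b_i$ in turn, and Lemma~\ref{l.bases} for the base. This gives
\[
\sum_{\text{pinned frames}}\frac w{u_1u_2\sigma_1\sigma_2\sigma_3}\gg\frac1\lambda\left(\frac{\varphi(h)}h\,e^{-\Lambda}\ln x\right)^3\cdot e^{3\Lambda/2}\cdot e^{3\Lambda/2}L^{-2}=\left(\frac{\varphi(h)}h\right)^3\frac{(\ln x)^3}{\lambda L^2}\, .
\]
All weights are at most $1$. So by Lemma~\ref{l.barrier}, for some absolute constant $c'>0$, the good pinned triangles have total weight at least
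\[
c'\left(\frac{\varphi(h)}h\right)^3\frac x{\lambda L^2}-O\left(\frac x{\ln x}\right).
\]
Since $\varphi(h)/h\gg1/\lambda$ and $L=\lambda^{100}$, the error term is negligible.
\end{proof}

\end{document}
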